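\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\FS}{{\mathrm{FS}}}
\newcommand{\hg}{\hat g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{Bifurcating black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension $D=2n+1$, the Myers--Perry black holes with equal angular momenta form, up to scale, a one-parameter family with symmetry group $\R\times U(n)$. We prove that when $D\geq 7$, new stationary, asymptotically flat vacuum black holes bifurcate from this family at infinitely many parameter values, which accumulate at the extremal one. If $n$ is an odd prime, the new solutions can be chosen to have exactly two independent Killing fields, the least number that the rigidity theorem allows. This proves a conjecture of Reall in dimensions $7,11,15,23,\dots$. In every odd dimension $D\geq7$ we also obtain black holes with spherical horizon and a maximal torus of rotations which are not Myers--Perry metrics.
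\end{abstract}

\maketitle

\section{Introduction}

In 1986 Myers and Perry \cite{MyP} extended the Kerr metric to all spacetime dimensions $D>4$. Their black holes are stationary, asymptotically flat solutions of the vacuum Einstein equations, and they are invariant under a maximal torus of the rotation group $SO(D-1)$. So are the black rings \cite{ER} and the other exact solutions found since. The equations are known to force much less. By the rigidity theorem \cite{HIW}, \cite{MI}, an analytic stationary black hole with a nondegenerate rotating horizon has \emph{one} rotational Killing field besides the stationary one. Reall \cite{Re} conjectured that in more than four dimensions there are stationary, asymptotically flat vacuum black holes with only two commuting Killing fields. In this paper we prove this in infinitely many dimensions, beginning with $D=7$.

We first recall the earlier evidence, which is of two kinds. On one side there are approximate or partial solutions. Helical black rings were obtained in a formal long-wavelength expansion in \cite{EHNO}. Extremal near-horizon geometries with a single rotational symmetry were constructed in \cite{KL}, but these are not asymptotically flat.

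On the other side there is linear theory. Dias, Figueras, Monteiro, Reall and Santos \cite{DFMRS} found numerically a stationary zero mode of the Myers--Perry metrics with equal angular momenta in $D=9$, and predicted that black holes with a single rotational symmetry branch off there. For $D=7$ see \cite{DMS}. Durkee and Reall \cite{DR} showed that in odd dimensions $D\geq7$ the near-horizon limit of this family has modes below the Breitenlohner--Freedman bound. Hollands and Ishibashi \cite{HI} proved that such modes yield perturbations with negative canonical energy in the sense of \cite{HW}. Related `bumpy' black holes, which keep the whole torus, were predicted in \cite{EM} and computed numerically in \cite{DSW}, \cite{EFM}. To our knowledge, existence has not been proved for any of these black holes.

\medskip

We now state the results.

\begin{definition}\label{de:bh}
By a \emph{vacuum black hole} we mean a Ricci-flat Lorentz metric on the exterior region $\R_t\times(1,\infty)_r\times S^{D-2}$ such that:
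\begin{itemize}
\item[i)] $\del_t$ is a Killing field and the level sets of $t$ are spacelike;
\item[ii)] the metric differs from the Minkowski metric by $O(r^{3-D})$ as $r\to\infty$, with corresponding decay of its derivatives;
\item[iii)] it extends smoothly at $r=1$ to a bifurcate Killing horizon with bifurcation surface $S^{D-2}$.
\end{itemize}
\end{definition}

Let $D=2n+1$, and let $\xi$ generate the Hopf action on $S^{2n-1}\subset\C^n$. The Myers--Perry metrics with equal angular momenta and horizon at $r=1$ form a family $g_a$, where $|a|<a_*:=\sqrt{1-1/n}$. The value $a=0$ gives the Schwarzschild metric, and $a_*$ is the extremal limit.

\begin{theorem}\label{th:1}
Let $n$ be an odd prime and $D=2n+1$. There are infinitely many values $a\in(0,a_*)$, accumulating at $a_*$, for which $g_a$ is the limit, smoothly on compact sets, of vacuum black holes whose only Killing fields are the linear combinations of $\del_t$ and $\xi$.
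\end{theorem}

The same proof, with a different symmetry group, produces bumpy black holes.

\begin{theorem}\label{th:2}
Let $D=2n+1\geq7$. There are infinitely many values $a\in(0,a_*)$, accumulating at $a_*$, for which $g_a$ is the limit of $U(1)^n$-invariant vacuum black holes that are not isometric to any Myers--Perry metric.
\end{theorem}

The strategy is the one by which Mazzeo and Pacard \cite{MaP} broke the rotational symmetry of the Delaunay nodoids. One imposes a well-chosen smaller symmetry group and shows that the index of the Jacobi operator in this class is unbounded as the family degenerates. Each jump of the index then gives a bifurcation. Here the degeneration is the formation of a long throat as $a\to a_*$, and each sufficiently long piece of the throat carries a negative direction. The eigenvalue responsible for this is the one found in \cite{DR}, and its relation to negative energy is the idea of \cite{HI}. We derive what we need directly.

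The main new difficulty is that the Einstein action has infinitely many positive and infinitely many negative directions. Only a relative index is defined, and crossings of opposite signs might cancel. We exclude this by constructing an almost maximal negative subspace which is compatible with the throat modes. In order to remove all further continuous symmetry, we use a group which is finite modulo the Hopf circle and normalizes no nonzero proper subalgebra of $\mathfrak{su}(n)$.

\section{Myers--Perry metrics in imaginary time}

Throughout, $n\geq3$, $m=2n$ and $N=n-1$. The round metric on $S=S^{2n-1}$ is $g_S=\sigma^2+g_\FS$, where $\sigma(\xi)=1$, $d\sigma=2\omega_\FS$, and the Fubini--Study metric on $\C P^N$ has Einstein constant $2n$. The Myers--Perry metric with equal angular momenta is
\begin{equation}\label{eq:mp}
\begin{aligned}
&-dt^2+V^{-1}dr^2+r^2g_S+\mu r^{2-2n}(dt-a\sigma)^2\\
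&\qquad=-\alpha^2dt^2+V^{-1}dr^2+r^2q\,(\sigma-\Omega\,dt)^2+r^2g_\FS ,
\end{aligned}
\end{equation}
where
\[
q=1+\mu a^2r^{-2n},\quad V=q-\mu r^{2-2n},\quad \alpha^2=V/q,\quad \Omega=\mu a r^{-2n}/q .
\]
The metric $g_a$ has $\mu=1/(1-a^2)$. Its horizon $r=1$ has angular velocity $\Omega(1)=a$ and surface gravity $\kappa=(N-na^2)/\sqrt{1-a^2}$. The ratio $a/\kappa$ has positive derivative, and rescaling multiplies both quantities by the same factor. Hence they are local coordinates on the two-parameter family (\ref{eq:mp}).

\begin{lemma}\label{le:kill}
The Killing algebra of $g_a$ is $\R\del_t\oplus\mathfrak u(n)$ if $a\neq0$, and $\R\del_t\oplus\mathfrak{so}(m)$ if $a=0$.
\end{lemma}

\begin{proof}
The Kretschmann scalar is an analytic function of $r$. It is asymptotic to a positive multiple of $r^{-4n}$, so it is not constant. A Killing field therefore annihilates $r$ and commutes with $\nabla r$. By the first line of (\ref{eq:mp}) it then preserves each of $dt^2$, $g_S$ and $(dt-a\sigma)^2$.
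\end{proof}

Pass to corotating coordinates, replacing $\sigma$ by $\sigma+a\,dt$. Let $\gamma$ be the metric induced on $\Sigma=(1,\infty)\times S$, and let $x$ be the distance to the horizon in $\Sigma$. The lapse is $\alpha$, the shift is $\beta=(a-\Omega)\xi$, and the second fundamental form is
\begin{equation}\label{eq:K}
K=\frac{\Lie_\beta\gamma}{2\alpha}=2n\Omega\;dx\cdot r\sqrt q\,\sigma ,
\end{equation}
where the dot is the symmetric product. Since $\tr K=0$, the Einstein equations give
\begin{equation}\label{eq:max}
R_\gamma=|K|^2,\qquad \Delta_\gamma\alpha=|K|^2\alpha .
\end{equation}

To treat the horizon we use complex metrics, as in \cite{GH}; for the ellipticity of the stationary problem compare \cite{AKW}. Let $M=\R^2\times S$, with polar coordinates $(\varrho,\theta)$ on $\R^2$, and put $r^2=1+\varrho^2$ and $t=i\theta/\kappa$. Then
\[
\hg_a=e_0^2+\gamma,\qquad e_0=\kappa^{-1}\alpha\,d\theta,
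\]
is a smooth Riemannian metric on $M$. The metric $g_a$ becomes $A^*\hg_a$, where
\[
A=I+i\kappa^{-1}(a-\Omega)\,d\theta\otimes\xi
\]
is a smooth automorphism of $TM\otimes\C$.

Fix a closed subgroup $\Gamma\subset U(n)$ with the following two properties.
\begin{itemize}
\item[($\Gamma1$)] $\Gamma$ contains the scalars and acts irreducibly on $\C^n$.
\item[($\Gamma2$)] Some real $\Gamma$-invariant polynomial of bidegree $(2,2)$ is nonconstant on $S$.
\end{itemize}
A complex tensor on $M$ is \emph{admissible} if it is invariant under $\Gamma$ and under rotations of $\R^2$, and if the reflection $\theta\mapsto-\theta$ takes it to its complex conjugate. Away from $\varrho=0$, admissible tensors correspond to real tensors on the exterior region which are invariant under $\Gamma$ and $\del_t$. All our spaces of tensors on $M$ are real vector spaces of admissible tensors. The word `average' refers to the action of $U(n)$ unless another group is named.

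Let $X_1,X_2$ be $\xi$-invariant vector fields. Then $X_1$ and $A^{-1}X_1$ act in the same way on $\xi$-invariant functions, and
\[
A[A^{-1}X_1,A^{-1}X_2]=[X_1,X_2]+\Phi(X_1,X_2),\qquad \Phi=i\kappa^{-1}d\Omega\wedge d\theta\otimes\xi .
\]
The tensor $\Phi$ is smooth on $M$ and is $O(r^{-m})$. From now on we let a tensor $T$ on $M$ represent the spacetime tensor $A^*T$. By the Koszul formula, the connection of $A^*(\hg_a+h)$ then acts on $\xi$-invariant tensors as the connection of $\hg_a+h$ plus an algebraic term linear in $\Phi$. Thus the Einstein equations for $A^*(\hg_a+h)$ are those for $\hg_a+h$, up to rapidly decaying terms of lower order.

\begin{lemma}\label{le:lor}
Let $h$ be a smooth admissible symmetric $2$-tensor which is uniformly small and is $O(r^{2-m})$, with corresponding decay of its derivatives. If $A^*(\hg_a+h)$ is Ricci-flat, then it defines a $\Gamma$-invariant vacuum black hole.
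\end{lemma}

\begin{proof}
Conditions i) and ii) of Definition \ref{de:bh} hold once we return to nonrotating coordinates. A smooth rotation-invariant symmetric tensor on $\R^2\times S$ is a combination of $d\varrho^2+\varrho^2d\theta^2$ and of products of $\varrho\,d\varrho$, $\varrho^2d\theta$ and $1$-forms on $S$. The coefficients are smooth functions of $\varrho^2$ and of the point of $S$. Put $x_1=\varrho\cosh\kappa t$ and $x_0=\varrho\sinh\kappa t$. The first three generators become
\[
dx_1^2-dx_0^2,\qquad x_1dx_1-x_0dx_0,\qquad -i(x_1dx_0-x_0dx_1),
\]
and $\varrho^2=x_1^2-x_0^2$. So the Lorentz metric extends smoothly to $x_1=|x_0|$, which is a bifurcate Killing horizon for the boost.
\end{proof}

\section{The throat}

Set
\[
\vartheta=\sqrt n\,\sigma,\qquad b_0=\vartheta^2+g_\FS,\qquad E=\sqrt{nN},\qquad \lambda=\sqrt{2nN}.
\]

\begin{lemma}\label{le:throat}
As $a\to a_*$ we have, smoothly on bounded intervals of $x$,
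\[
\gamma\to dx^2+b_0,\qquad K\to2E\,dx\cdot\vartheta,\qquad \alpha/\kappa\to\lambda^{-1}\sinh\lambda x .
\]
\end{lemma}

\begin{proof}
The function $r(x)$ solves $r''=V_r/2$ with $r(0)=1$ and $r'(0)=0$. At $a=a_*$ and $r=1$ we have $q=n$, $V_r=0$ and $V_{rr}=2\lambda^2$. Hence $r(x)\to1$, which with (\ref{eq:K}) gives the first two limits. The function $y=r'/r''(0)$ solves $y''=V_{rr}y/2$ with $y(0)=0$ and $y'(0)=1$. Since $\alpha/\kappa=y\sqrt{q(1)/q}$, the third limit follows.
\end{proof}

Now translate far out in $x$, rescale $t$, and add a constant multiple of $\xi$ to the shift. In the limit we obtain the \emph{model throat} on $\R\times S$:
\begin{equation}\label{eq:model}
\gamma=dx^2+b_0,\quad \alpha=e^{\lambda x},\quad \beta=2\sqrt N\lambda^{-1}e^{\lambda x}\xi,\quad K=2E\,dx\cdot\vartheta .
\end{equation}
It is a stationary vacuum solution with $|K|^2=\lambda^2$. Given $L$, once $a$ is close enough to $a_*$ the slice $\Sigma$ contains any prescribed number of disjoint shells $[x_j,x_j+L]\times S$, with $x_j>2$, on which $(\gamma,K,d\log\alpha)$ is as close as we wish to its value in the model.

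\section{Spectral analysis of the Jacobi operator}

\subsection{Function spaces and gauge}
Norms and $\nabla$ on $M$ refer to $\hg_a$. We divide integrals over $M$ by $2\pi/\kappa$, so that $\int_M f=\int_\Sigma f\alpha\,dv_\gamma$. Let $\|\cdot\|$ be the $L^2$ norm and $(\cdot,\cdot)$ the complex \emph{bilinear} $L^2$ pairing. The latter is real on admissible tensors. It is positive on the real ones and negative on the imaginary ones.

Let $H$ be the completion of the compactly supported symmetric $2$-tensors in the norm $\|\nabla h\|$. By Hardy's inequality this norm controls $\|h/r\|$, and the space $H$ does not depend on $a$. Let $\cX$ be the space of vector fields for which $\nabla^2X$, $r^{-1}\nabla X$ and $r^{-2}X$ lie in $L^2$. Let $\cC^k_w$ be the weighted $C^{k,1/2}$ space of tensors decaying like $r^{-w}$.

On the end of $M$, admissible tensors are vector-valued functions on the complement of a ball in $\R^m$, so the standard asymptotically Euclidean theory applies (see \cite{Ba}). It shows that $\nabla^*\nabla$ is an isomorphism $\cC^2_w\to\cC^0_{w+2}$ for $0<w<m-2$, and an isomorphism $\cX\to L^2$ because $m>4$. Lower order terms involving $\Phi$ or the curvature are compact. We write $\equiv$ for equality modulo compact forms or operators.

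Let $Q_a$ be the Hessian of $-\int R\,dv$ at $g_a$. It is a bounded form on $H$. Its null vectors solve the linearized Einstein equations, and we call them \emph{Jacobi fields}. Put $\cD_aX=\Lie_Xg_a$ and $B_a=\dv_{g_a}-\frac12d\tr_{g_a}$. The elements of $\cD_a\cX$ are Jacobi fields, and $B_a\cD_a\equiv-\nabla^*\nabla$. The form
\[
Q^\flat_a(h)=Q_a(h)+(B_ah,B_ah)
\]
is the one associated with $h\mapsto\frac12\Delta_L(h-\frac12(\tr h)g_a)$, where $\Delta_L$ is the Lichnerowicz Laplacian of $g_a$. Write $h=h_0+D^{-1}(\tr h)\hg_a+ih_1$ with $h_0,h_1$ real and trace-free. Then
\begin{equation}\label{eq:sym}
Q_a^\flat(h)\equiv\tfrac12\|\nabla h_0\|^2-\tfrac{D-2}{4D}\|\nabla\tr h\|^2-\tfrac12\|\nabla h_1\|^2 .
\end{equation}
In particular $Q_a^\flat$ is Fredholm. Since $B_a\cD_a$ might fail to be invertible for some $a$, we modify the gauge.

\begin{lemma}\label{le:gauge}
There is a smooth family of operators $B_a':H\to L^2$ such that $B'_a\cD_a:\cX\to L^2$ is invertible for every $a$, and $B'_a-B_a$ has finite rank and a smooth, compactly supported integral kernel.
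\end{lemma}

\begin{proof}
The operator $\cD_a$ is injective by Lemma \ref{le:kill}, and it has closed range because $B_a\cD_a$ is Fredholm. So it has a left inverse $\cD_a^{-1}$ depending continuously on $a$. The operator $C_a=-(\nabla^*\nabla+B_a\cD_a)\cD_a^{-1}$ is compact, and $(B_a+C_a)\cD_a=-\nabla^*\nabla$. Approximate $C_a$ in norm, locally in $a$, by operators of the required type, and patch these with a partition of unity in $a$.
\end{proof}

Put $Q'_a(h)=Q_a(h)+(B'_ah,B'_ah)$, so that $Q'_a\equiv Q_a^\flat$. Testing against $\cD_a\cX$ shows that $\ker Q'_a$ consists of the Jacobi fields with $B'_ah=0$. By elliptic regularity, the kernels of $Q_a'$ and $Q^\flat_a$ consist of smooth tensors in $\cC^2_{m-3}$. We call $a$ \emph{regular} if $\ker Q'_a=0$, or equivalently if every Jacobi field lies in $\cD_a\cX$. Otherwise $a$ is \emph{singular}.

\subsection{Geometric Jacobi fields}
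We shall use several times the identity, valid for any metric $g$ and its own connection,
\begin{equation}\label{eq:transport}
\nabla^2X=\mathrm{Rm}*X+1*\nabla(\Lie_Xg).
\end{equation}
Along any curve this is a linear ordinary differential equation for $(X,\nabla X)$.

\begin{lemma}\label{le:pure}
Let $h\in\cC^2_{m-3}$ be smooth. Suppose that $h=\Lie_Xg_a$ on the exterior region, where $X$ is invariant under $\Gamma$ and $\del_t$. Then $h\in\cD_a\cX$.
\end{lemma}

\begin{proof}
The coefficients and the source of (\ref{eq:transport}) are smooth on $M$. Integrating radially, we see that $X$ and all its derivatives are bounded near $\{\varrho=0\}$. This set has codimension two, so $X$ extends smoothly to $M$.

Near infinity, in nonrotating Cartesian coordinates, (\ref{eq:transport}) gives
\[
|\del^2X|\leq C\big(r^{-m}|X|+r^{1-m}|\del X|+r^{2-m}\big).
\]
By Gronwall's inequality $\del X$ is bounded. Hence $\del^2X=O(r^{2-m})$, and $X$ is an affine field plus $O(r^{4-m})$. The affine field is a Killing field of Minkowski space which is invariant under $\del_t$ and $\Gamma$. By ($\Gamma1$) and Schur's lemma it is a combination of $\del_t$ and $\xi$. After subtracting it, $X\in\cX$.
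\end{proof}

\begin{proposition}\label{pr:birk}
A smooth $U(n)$-invariant Jacobi field $h\in\cC^2_{m-3}$ lies in $\cD_a\cX$.
\end{proposition}

\begin{proof}
On the exterior region, a stationary $U(n)$-invariant metric close to $g_a$ can be brought by an equivariant change of coordinates to the form of the second line of (\ref{eq:mp}). Now $V,q,\Omega,f$ are unknown functions of $r$, and $\alpha^2=e^{2f}V/q$. If the metric is smooth on $M$, these functions are smooth in $r$ up to the horizon. Write
\[
\del=r\frac d{dr},\qquad y=1+\frac{\del q}{2q},\qquad \varpi=(y-1)(y+N).
\]
The horizontal, mixed and vertical Einstein equations, and the radial null Raychaudhuri equation, are
\begin{gather*}
\del V+(\del f+2N)V=2n-2q,\qquad r^{2n}q^2e^{-f}\del\Omega=j,\\
V\del y+(2n-2q)y=2Nq-J,\qquad (y+2N)\del f=\del y+2\varpi .
\end{gather*}
Here $j$ is a constant and $J=j^2/(2q^2r^{4N+2})$. The quantities
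\[
Z=\del q+2n(q-1),\qquad w=(y+2N)V\del f
\]
vanish for the metrics (\ref{eq:mp}). The last two equations become
\begin{equation}\label{eq:ZJ}
\del Z=2qw/V,\qquad J=Z+2n(1-y)+2V\varpi-w .
\end{equation}
Since $(\del+4y+4N-2)J=0$, differentiating the second of these gives
\[
\del(Vw)+\Big(4N+\del f+\frac{2\varpi}{y+2N}\Big)Vw=2V(y+2N)Z .
\]

Let $\delta$ denote the variation in the direction $h$ at fixed $r$. With an integrating factor $\iota(r)>0$ which is smooth up to $r=1$, we obtain
\[
\del\big(\iota V^2q^{-1}\del\,\delta Z\big)=4\iota V(y+2N)\,\delta Z ,\qquad y+2N=\frac nq+N>0 .
\]
Multiply by $\delta Z$ and integrate from the horizon, where $V=0$. This shows that $(\delta Z)^2$ is nondecreasing. It tends to zero at infinity, so $\delta Z=0$. Then $\delta w=0$, and $\delta f=0$ because $\delta f$ decays.

It follows that $\delta q=c_1r^{-2n}$, that $\delta V$ is determined by $c_1$ up to a term $c_2r^{-2N}$, and that $\delta\Omega$ is determined by $c_1$ and $\delta j$. The second equation in (\ref{eq:ZJ}) is a nontrivial linear relation among $c_1,c_2,\delta j$. The variation therefore lies in a space of dimension two, and so it is tangent to the family (\ref{eq:mp}). Because $h$ is smooth on $M$ and decays, it changes neither the surface gravity nor the angular velocity of the horizon. These are coordinates on the family, so $\delta q=\delta V=\delta\Omega=0$. Now apply Lemma \ref{le:pure}.
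\end{proof}

\subsection{The singular values}

\begin{proposition}\label{pr:discrete}
The singular values form a discrete subset of $(-a_*,a_*)$, with no accumulation point in this interval.
\end{proposition}

\begin{proof}
If $Q_a^\flat$ is nondegenerate, then $B_a\cD_a$ is injective and hence invertible. Any Jacobi field can then be changed by an element of $\cD_a\cX$ so as to lie in $\ker Q^\flat_a$, and so $a$ is regular. Since $Q_a^\flat$ is analytic in $a$, it suffices by the analytic Fredholm theorem to show that $\ker Q_0^\flat=0$.

Let $h\in\ker Q^\flat_0$, so that $\nabla^*\nabla h=2\mathring Rh$ on the Riemannian Schwarzschild metric $\hg_0$. Both $\tr h$ and $B_0h$ are harmonic and decay, so they vanish. Thus $h$ is a Jacobi field. By Proposition \ref{pr:birk} its average is $\cD_0X$, and $\nabla^*\nabla X=0$. So the average vanishes.

Put $d=2n-1$. The representations of $SO(d+1)$ which occur in $h$ have highest weights $(l,j,0,\dots,0)$ with $l\geq j$ and $j\leq2$. Since $-1\in\Gamma$, the sum $l+j$ is even. When $l+j\leq2$, Schur's lemma shows that the $\Gamma$-invariant vectors are $U(n)$-invariant. Hence only $l+j\geq4$ occurs.

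Along a sphere $S$ of radius $r$ we have $r\nabla=\nabla^s:=\nabla^0+s\Theta$, where $s=\sqrt V\in[0,1]$. Here $\nabla^0$ is the connection of the unit sphere and $\nabla^1$ is the flat connection of $\R^{d+1}\oplus\R$. In $L^2(S)$,
\[
\|\nabla^0h\|^2\geq2d\|h\|^2,\qquad \|\nabla^1h\|^2\geq2(d+1)\|h\|^2\geq\|\Theta h\|^2 .
\]
For the first inequality, the Casimir number $l(l+d-1)+j(j+d-3)$ is at least $4d$, while that of $SO(d)$ on the fibre is at most $2d$. For the second, the Cartesian components of $h$ contain no spherical harmonics of degree $0$ or $1$, since these only produce $l+j\leq3$. For the third, $\Theta^*\Theta$ is bounded by the Casimir operator of $SO(d+1)$ on the fibre. Consequently
\[
\|\nabla^sh\|^2=(1-s)\|\nabla^0h\|^2+s\|\nabla^1h\|^2-s(1-s)\|\Theta h\|^2\geq\tfrac{3d}2\|h\|^2 .
\]

The sectional curvatures of the coordinate planes of $\hg_0$ are $r^{-d-1}$ times $d(d-1)/2$, $-(d-1)/2$ and $1$. It follows that the largest eigenvalue of $2\mathring R$ is $k^2r^{-d-1}$, where $k^2=(d-1)(d+2)$. On the other hand,
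\[
-r^k\Delta r^{-k}=k^2r^{-d-1}-k(k-d+1)r^{-2},
\]
so the integral of $|\nabla_{\del_x}h|^2$ is at least that of this function times $|h|^2$. Altogether,
\[
0=\int|\nabla h|^2-2\langle\mathring Rh,\bar h\rangle\geq\Big(\frac{3d}2-k(k-d+1)\Big)\int\frac{|h|^2}{r^2}.
\]
The constant is positive, because $k(k-d+1)=(d-1)(d+2-k)$ and $k>d+\frac12-\frac3{2(d-1)}$. Hence $h=0$.
\end{proof}

\subsection{The Hamiltonian form}
A tensor $h\in H$ amounts to a variation $(\delta\gamma,\delta\alpha,\delta\beta)$. Its imaginary part is $h_1=2e_0\cdot u$, where $u=\delta\beta^\flat/\alpha$. With $\nu=d\log\alpha$ one computes
\begin{equation}\label{eq:odd}
\begin{gathered}
\dv h_1=(\dv_\gamma u+2\langle u,\nu\rangle)e_0,\qquad \delta(\tr K)=\dv_\gamma u+\langle u,\nu\rangle,\\
|\nabla_{e_0}h_1|^2=2|u|^2|\nu|^2+6\langle u,\nu\rangle^2\geq8\langle u,\nu\rangle^2 .
\end{gathered}
\end{equation}
Hence $c(h)=i\sqrt2\,\delta(\tr K)\,e_0$ defines a bounded map $H\to L^2$. Put
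\[
F(h)=Q_a(h)+(c(h),c(h)),\qquad \mathcal Rh=h+\cD_a(B'_a\cD_a)^{-1}\big(c(h)-B_a'h\big).
\]
Then $B'_a\mathcal Rh=c(h)$, and so
\begin{equation}\label{eq:R}
Q_a'(\mathcal Rh)=F(h).
\end{equation}

Up to a divergence, the action is $-\int_\Sigma\alpha(R_\gamma+|K|^2-(\tr K)^2)\,dv_\gamma$. For an arbitrary symmetric tensor $\Pi$ on $\Sigma$, this equals
\[
\cH-\int_\Sigma\alpha|\Pi-K|^2+\int_\Sigma\alpha(\tr K)^2,
\]
where
\[
\cH=\int_\Sigma\big[\alpha(|\Pi|^2-R_\gamma)-\langle\Pi,\Lie_\beta\gamma\rangle\big]dv_\gamma .
\]
Thus the background, with $\Pi=K$, is a critical point of $\cH$ for compactly supported variations. Let $\cH_2$ be half the Hessian there. For every choice of $\delta\Pi$,
\begin{equation}\label{eq:FH}
F(h)=2\cH_2(\delta\gamma,\delta\Pi,\delta\alpha,\delta\beta)-2\int_\Sigma\alpha\,|\delta(\Pi-K)|^2 .
\end{equation}
The same formula holds on the model throat.

We now construct the large negative subspace. Set
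\[
c_m=\frac{4(m-1)}{m-2},\qquad p=c_m-1,\qquad \chi_0=\frac m{m-2}.
\]
Let $\chi(x)\geq\chi_0$ be smooth, equal to $\chi_0$ for $x\leq1$, and equal to a constant $\chi_1$ for $x\geq2$. For $\mathbf v=(\phi,\delta\beta)$, define $h_\chi\mathbf v$ to be the variation with this $\delta\beta$ and with
\[
\delta\gamma=\frac4{m-2}\phi\gamma,\qquad \delta\alpha=(\chi-1)\phi\alpha .
\]
For $\chi\equiv\chi_0$ the real part is a multiple of $\hg_a$. So $h_{\chi_0}$ identifies the space of pairs $\mathbf v$ with the subspace $H_-=\{h_0=0\}$ of $H$, and we regard $h_\chi$ as a bounded map $H_-\to H$.

\begin{lemma}\label{le:neg}
We have $F(h_\chi\mathbf v)=-2\int_M\cE(\mathbf v)$, where
\begin{align*}
\cE(\mathbf v)={}&c_m\chi|\nabla\phi|^2+\frac{c_m}2\big[(\chi-p)|K|^2-\Delta_\gamma\chi-2\langle d\chi,\nu\rangle\big]\phi^2\\
&+\Big|\frac{\Lie_{\delta\beta}\gamma}{2\alpha}+(p-\chi)\phi K\Big|^2 .
\end{align*}
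\end{lemma}

\begin{proof}
The set $\{\varrho=0\}$ has zero capacity, so we may assume that $\mathbf v$ has compact support in $\Sigma$. With $U=1+\eps\phi$, evaluate $\cH$ along the curve
\[
\big(U^{4/(m-2)}\gamma,\ U^{-2}K,\ \alpha(1+\eps\chi\phi)/U,\ \beta+\eps\,\delta\beta\big).
\]
The shift term is affine in $\eps$. By (\ref{eq:max}) the remaining term is
\[
\int_\Sigma\alpha(1+\eps\chi\phi)\big(c_m\Delta_\gamma U+|K|^2(U^{-p}-U)\big).
\]
Hence
\[
\cH_2=c_m\int_\Sigma\alpha\big[\chi\phi\,\Delta_\gamma\phi+(\tfrac p2-\chi)|K|^2\phi^2\big].
\]
Integrating by parts and using $\Delta_\gamma\alpha=|K|^2\alpha$ gives the first line of $\cE$. The second line is $|\delta(\Pi-K)|^2$.
\end{proof}

\subsection{A negative direction in the throat}

\begin{proposition}\label{pr:mode}
On the model throat there is a smooth, compactly supported, $\Gamma$-invariant variation $\mathbf z=(\delta\gamma,\delta\Pi,0,0)$ with zero average which solves the linearization of the constraints $|\Pi|^2=R_\gamma$, $\dv\Pi=0$, and has $\cH_2(\mathbf z)<0$.
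\end{proposition}

\begin{proof}
\emph{Step 1: the harmonic.} Choose an even integer $\ell\geq2$ with
\begin{equation}\label{eq:BF}
8(\ell-1)(n-\ell)>n(n-1).
\end{equation}
For $n=3,4$ take $\ell=2$. For $n\geq5$ any even $\ell$ with $|\ell-\frac{n+1}2|\leq1$ will do.

By ($\Gamma1$), the polynomial in ($\Gamma2$) has no harmonic component of bidegree $(1,1)$. So its harmonic component of bidegree $(2,2)$ is nonzero. The $(\ell/2)$th power of that component is not divisible by the irreducible polynomial $|z|^2$, and hence has a nonzero harmonic projection of bidegree $(\ell,\ell)$. This gives a real $\Gamma$-invariant function $Y$ on $\C P^N$ with
\[
\Delta Y=-\Lambda Y,\qquad \Lambda=4\ell(\ell+N).
\]
Put $\Lambda'=\Lambda-4n=4(\ell-1)(\ell+n)$, and normalize $\int_SY^2dv_{b_0}=1$.

Let $d^cY=\omega_\FS(\nabla Y,\cdot)$. Let $Y^\pm$ be the Hermitian and anti-Hermitian parts of $\nabla^2Y$ on $\C P^N$, and let $Y^c$ be the symmetric part of $\nabla d^cY$. Bochner's formula gives
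\begin{gather*}
\tr Y^+=-\Lambda Y,\qquad \dv Y^c=-\tfrac12\Lambda'd^cY,\\
\int|Y^+|^2=\tfrac12\Lambda^2,\qquad \int|Y^-|^2=\int|Y^c|^2=\tfrac12\Lambda\Lambda' .
\end{gather*}
Since $d\vartheta=2\sqrt n\,\omega_\FS$, we also have $\dv(2\vartheta\cdot dY)=-\Lambda Y\vartheta+2\sqrt n\,d^cY$ on $(S,b_0)$.

\emph{Step 2: reduction to $S$.} Consider data of the form
\[
\gamma=e^{2f}dx^2+b,\qquad \Pi=2e^fdx\cdot\omega+e^{-f}\pi .
\]
Here $f,b,\omega,\pi$ are a function, a metric, a $1$-form and a trace-free tensor on $S$. They are $\xi$-invariant and depend on $x$, and we require $dv_b=dv_{b_0}$. The model has $(f,b,\omega,\pi)=(0,b_0,E\vartheta,0)$. With $P=2|\omega|^2-R_b$,
\begin{equation}\label{eq:ham}
|\Pi|^2-R_\gamma=P+2e^{-f}\Delta_be^f+e^{-2f}\big(\tfrac14|b'|^2+|\pi|^2\big).
\end{equation}
The shift term in $\cH$ is a fixed linear functional of $\omega(\xi)$. The linearization of $\dv\Pi=0$ is
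\begin{equation}\label{eq:mom}
\delta\omega'+\dv\delta\pi=0,\qquad \dv\delta(e^{2f}\omega^\sharp)=0 .
\end{equation}

For constants $u,v,\eta,\zeta$, put $s=v+2Nu$ and define the trace-free tensors
\begin{align*}
k&=2vY\vartheta^2+2uYg_\FS+\frac2\Lambda\big(sY^++(N-1)\zeta Y^-\big)+\frac{4\sqrt n\,\eta}\Lambda\,\vartheta\cdot d^cY,\\
\tau&=-\frac{2E}\Lambda\Big(\eta\,\vartheta\cdot dY+\frac\zeta{\sqrt n}Y^c\Big).
\end{align*}
Then
\[
\dv\tau=E\eta Y\vartheta+\frac E{\sqrt n\,\Lambda}(\Lambda'\zeta-2n\eta)\,d^cY .
\]
Let $(b_\eps,\omega_\eps)$ be a curve through $(b_0,E\vartheta)$ with velocity $(k,\dv\tau)$, with fixed volume form, and with $\omega_\eps(\xi)$ affine in $\eps$. Along it, write $P=\eps P_1Y+O(\eps^2)$ and $\int_SP=\eps^2P_2+O(\eps^3)$. The constants $P_1,P_2$ are computed in Step 3.

For $w\in C_c^\infty(\R)$ define $\mathbf z$ by
\[
\delta b=wk,\quad \delta\omega=w\dv\tau,\quad \delta\pi=-w'\tau,\quad \delta f=wP_1Y/(2\Lambda).
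\]
The linearization of (\ref{eq:ham}) vanishes, and the first equation of (\ref{eq:mom}) holds. So does the second, since $Y\xi$ and $(d^cY)^\sharp$ are divergence-free. By (\ref{eq:ham}),
\begin{equation}\label{eq:H2}
\cH_2(\mathbf z)=\int_\R e^{\lambda x}\big(\mathcal A\,w'^2+\mathcal U\,w^2\big)dx,\qquad \mathcal U=\frac{P_1^2}{2\Lambda}+P_2,
\end{equation}
where
\[
\mathcal A=\int_S\tfrac14|k|^2+|\tau|^2=v^2+2Nu^2-2us+\frac{s^2}2+\frac{n^2}\Lambda\Big(2\eta^2+\frac{\Lambda'\zeta^2}2\Big).
\]

\emph{Step 3: computation of $P_1$ and $P_2$.} Write a $\xi$-invariant metric on $S$ as $b=e^{2f_1}\tilde\vartheta^2+e^{2f_2}\tilde g$. Here $\tilde\vartheta(\xi)=\sqrt n$, and $\tilde g$ is a metric on $\C P^N$ to which the operators below refer. Modulo terms quadratic in $df_1,df_2$,
\begin{equation}\label{eq:Rb}
R_b=e^{-2f_2}\big(\tilde R-2\Delta f_1-2(2N-1)\Delta f_2\big)-\tfrac14e^{2f_1-4f_2}|d\tilde\vartheta|^2,
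\end{equation}
with the full tensor norm. The functional $\mathcal S(b)=\int_S(\lambda^2e^{-2f_1}-R_b)\,dv_b$ is the integral, with respect to the volume form of $\tilde\vartheta^2+\tilde g$, of
\begin{multline}\label{eq:S}
e^{f_1+2(N-1)f_2}\Big[-\tilde R-2(2N-1)\langle df_2,df_1+(N-1)df_2\rangle\\
+\tfrac14e^{2f_1-2f_2}|d\tilde\vartheta|^2+\lambda^2e^{2f_2-2f_1}\Big].
\end{multline}
Since $\mathrm{Ric}(b_0)=\lambda^2\vartheta^2$, the metric $b_0$ is critical for $\mathcal S$. Therefore the coefficient $\mathcal S_2$ of $\eps^2$ in $\mathcal S(b_\eps)$ depends only on $k$ modulo Lie derivatives of $b_0$ along $\xi$-invariant fields. The same is true of $\delta R_b$, since $R_{b_0}$ is constant.

Subtract from $k$ the Lie derivative along the horizontal lift of $(N-1)\zeta\nabla Y/\Lambda$, and put
\[
z=(N-1)\zeta-s,\qquad y=s-\eta,\qquad \psi=s-2u .
\]
What remains of $k$ is tangent to the family in which $f_1=\eps vY$, $f_2=\eps uY$, the metric $\tilde g$ is K\"ahler with K\"ahler form $\tilde\omega$, and
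\[
\tilde\omega=\omega_\FS-\frac{\eps z}\Lambda dd^cY,\qquad d\tilde\vartheta=2\sqrt n\Big(\tilde\omega-\frac{\eps y}\Lambda dd^cY\Big).
\]
Along this family the volume and the total scalar curvature of $\tilde g$ are constant. To first order its volume density is $1+\eps zY$, and $\tilde R=4nN+\eps\Lambda'zY$. Also $\frac14|d\tilde\vartheta|^2$ is $2n(N-2\eps y\Lambda^{-1}\Delta_{\tilde g}Y)$ plus a term of order $\eps^2$ whose integral is $2n\eps^2y^2+O(\eps^3)$. Substituting in (\ref{eq:Rb}) and (\ref{eq:S}), and using $\delta(2|\omega|^2)=4nN(\eta-v)Y$, we find
\begin{align*}
P_1={}&-\Lambda\psi-(N-1)(\Lambda'\zeta-4n\eta),\\
\mathcal S_2={}&-\Lambda'\psi z-2(2N-1)\Lambda\big(uv+(N-1)u^2\big)+8nN(v-u)^2\\
&+2n\big(2(\psi+2v-2u)y+y^2\big).
\end{align*}

Return to the curve $(b_\eps,\omega_\eps)$. The vertical part of $\omega_\eps$ contributes $\lambda^2e^{-2f_1}(1+\eps\eta Y)^2$ to $2|\omega_\eps|^2$. Its horizontal part, with respect to $b_\eps$, is
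\[
\frac{\eps E}{\sqrt n\,\Lambda}(\Lambda'\zeta-4n\eta)\,d^cY+O(\eps^2).
\]
Hence
\[
P_2=\mathcal S_2+2nN(\eta^2-4\eta v)+\frac{2N}\Lambda(\Lambda'\zeta-4n\eta)^2 .
\]
Collecting terms gives $\mathcal U=\Lambda\mathcal A+2n\mathcal B$, where, with $T=3v+2(N-1)u$,
\[
\mathcal B=T^2+4(N-1)(v-u)^2-2nT\eta+\frac{n^2}\Lambda\big(4n\eta^2-\Lambda'\zeta^2-2\Lambda'\zeta\eta\big).
\]

\emph{Step 4: the choice of constants.} Take
\[
u=1,\qquad v=2\ell,\qquad \eta=\frac\Lambda n,\qquad \zeta=\frac\eta{2(\ell-1)} .
\]
Substitution gives $\mathcal B=(2-4\ell)\mathcal A$, and so
\[
\mathcal U=-4(\ell-1)(n-\ell)\,\mathcal A .
\]
(For example, $n=3$ and $\ell=2$ give $\mathcal A=180$ and $\mathcal U=-720$, while $\lambda^2=12$.) By (\ref{eq:BF}) we have $\mathcal U+\lambda^2\mathcal A/4<0$. With $w=e^{-\lambda x/2}w_0$, the integral (\ref{eq:H2}) becomes
\[
\int_\R\mathcal A\,w_0'^2+(\mathcal U+\lambda^2\mathcal A/4)\,w_0^2 ,
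\]
which is negative when $w_0$ is a sufficiently wide bump function.
\end{proof}

\subsection{The index}
Let $L_a$ be the operator on $H$ which represents $Q'_a$ with respect to the norm $\|\nabla h\|$ of $\hg_a$. Let $P_a$ be its spectral projection for $(-\infty,0)$. By (\ref{eq:sym}), $P_a$ differs from the orthogonal projection onto $H_-$ by a compact operator. We may therefore define the relative index
\[
I(a)=-\ind\big(P_a:H_-\to\ran P_a\big)\in\mathbb Z .
\]
It is locally constant on the set of regular values.

\begin{lemma}\label{le:homot}
For every $\chi$ as above, $P_a\mathcal Rh_\chi:H_-\to\ran P_a$ is Fredholm of index $-I(a)$.
\end{lemma}

\begin{proof}
Let $T_s=(1-s)h_{\chi_0}+s\mathcal Rh_\chi$ for $0\leq s\leq1$. We claim that $-Q'_a(T_s\mathbf v)$ is bounded below by a coercive form plus a compact one. Since $-Q'_a(h)\leq C\|P_ah\|_H^2$, it follows that each $P_aT_s$ has closed range and finite-dimensional kernel. The lemma then follows from the homotopy invariance of the index of semi-Fredholm operators.

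With $\chi_s=(1-s)\chi_0+s\chi$ we have
\[
Q'_a(T_s\mathbf v)=Q_a(h_{\chi_s}\mathbf v)+(\omega_s,\omega_s),\qquad \omega_s=(1-s)B'_ah_{\chi_0}\mathbf v+s\,c(h_\chi\mathbf v).
\]
Modulo compact forms, $\phi$ and $\delta\beta$ decouple. By Lemma \ref{le:neg}, the part in $\phi$ is
\[
-2c_m\int_M\chi_s|\nabla\phi|^2+C(1-s)^2\|\nabla\phi\|^2
\]
with $C>0$. This is largest at $s=0$, where it is negative definite by (\ref{eq:sym}).

For the part in $\delta\beta$, put $y=\langle u,\nu\rangle$, $z=\dv_\gamma u+2y$ and $k=1+(\sqrt2-1)s$. Note that $k^2-1\geq s^2$. By (\ref{eq:sym}) and (\ref{eq:odd}), this part is
\[
-\tfrac12\|\nabla h_1\|^2+\|z\|^2-\|kz-\sqrt2\,sy\|^2\leq-\tfrac12\|\nabla h_1\|^2+2\|y\|^2\leq-\tfrac14\|\nabla h_1\|^2 ,
\]
where the first inequality comes from maximizing over $z$.
\end{proof}

\begin{proposition}\label{pr:index}
$I(a)\to+\infty$ as $a\to a_*$.
\end{proposition}

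\begin{proof}
Work first on the model. Let $W$ be a shell containing the support of $\mathbf z$ in its interior, and let $\chi=\chi_1$ on $W$. Consider
\[
G(\mathbf v)=F(\mathbf z)+2F(\mathbf z,h_\chi\mathbf v)-2\int_W\alpha\,\cE(\mathbf v),
\]
which depends only on $\mathbf v|_W$. Apply (\ref{eq:FH}), assigning $\delta\Pi=-2\phi K$ to $h_\chi\mathbf v$. This gives
\[
G(\mathbf v)\leq2\cH_2(\mathbf z)+4\cH_2(\mathbf z,h_\chi\mathbf v)-c_m(\chi_1-p)\lambda^2\int_W\alpha\phi^2 .
\]
Since $\mathbf z$ solves the linearized constraints, it is $\cH_2$-orthogonal to all variations of lapse and shift. Hence $|\cH_2(\mathbf z,h_\chi\mathbf v)|\leq C\|\phi\|_{L^2(W)}$, with $C$ independent of $\chi_1$. Fix $\chi_1>p$ so large that $\sup G<0$, and then fix the function $\chi$.

We claim that $\sup G<0$, the supremum being over $\Gamma$-invariant $\mathbf v$, remains true when $\mathbf z$ is transplanted to a shell of $\Sigma$ which is close enough to the model. Up to an overall positive factor, the coefficients of $G$ in the variables $(\phi,\delta\beta/\alpha)$ depend only on $(\gamma,K,d\log\alpha)$. Since $\mathbf z$ has zero average and $\cE\geq0$ on the shell, subtracting from $\mathbf v$ its average does not decrease $G$. The $\Gamma$-invariant Killing fields of $dx^2+b_0$ are spanned by $\del_x$ and $\xi$. So by Korn's inequality, $\int_W\alpha\,\cE$ is coercive in $H^1(W)$ on those $\mathbf v$ which have zero average. The supremum therefore depends continuously on the coefficients, which proves the claim.

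Given $k$, the remark after (\ref{eq:model}) provides, for all $a$ close to $a_*$, disjoint shells $W_1,\dots,W_k\subset\{x>2\}$ of this kind. They carry variations $\mathbf z_1,\dots,\mathbf z_k$.

By Lemma \ref{le:throat}, the metrics $\hg_a$ converge on $M_2=\{x\leq2\}\subset M$, and the coefficient of $\phi^2$ in the first line of $\cE$ is uniformly bounded there. Require $\phi|_{M_2}$ to be orthogonal to sufficiently many Neumann eigenfunctions of the limit metric. This defines a subspace $H_-'\subset H_-$, of codimension at most a constant $C_0$ independent of $a$ and $k$, on which the integral over $M_2$ of the first line of $\cE$ is at least $\int_{M_2}|\nabla\phi|^2$. Outside $M_2$ every term of $\cE$ is nonnegative.

It follows that there is $\eps>0$ such that, for $t\in\R^k$ and $\mathbf v\in H'_-$,
\[
F\Big(\sum t_j\mathbf z_j+h_\chi\mathbf v\Big)\leq-\eps|t|^2-2\int_{\Sigma\setminus\bigcup W_j}\alpha\,\cE(\mathbf v)\leq0 .
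\]
If the left side vanishes, then $t=0$. Lemma \ref{le:neg} then shows that $\phi=0$ and that $\delta\beta$ is a Killing field of $\gamma$. Now $Q'_a\geq0$ on $\ker P_a$, so by (\ref{eq:R}) the map
\[
\R^k\oplus H'_-\to\ran P_a,\qquad (t,\mathbf v)\mapsto P_a\mathcal R\Big(\sum t_j\mathbf z_j+h_\chi\mathbf v\Big),
\]
has a kernel of dimension at most $m(m+1)/2$. By Lemma \ref{le:homot} its index is at least $k-C_0-I(a)$. Hence $I(a)\geq k-C_0-m(m+1)/2$.
\end{proof}

\section{Vacuum deformations of Myers--Perry metrics}

\subsection{The Einstein operator}
For small $h\in\cC^2_{m-3}$, let $\mathcal G_a(h)$ be the Einstein tensor density of $A^*(\hg_a+h)$, regarded as the gradient of $-\int R\,dv$. By \S2, it is a smooth function of $(a,h)$ with values in $\cC^0_{m-1}$, and $\mathcal G_a(0)=0$. Its derivative in $h$ is symmetric, because the boundary terms at infinity are $O(r^{4-m})$. Therefore
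\[
\mathcal J_a(h)=\int_0^1(\mathcal G_a(sh),h)\,ds+\tfrac12(B'_ah,B'_ah)
\]
is a smooth real function, with gradient $\mathcal F_a(h)=\mathcal G_a(h)+(B_a')^{t}B'_ah$. Its Hessian at $0$ is $Q'_a$. The operator $d\mathcal F_a(0):\cC^2_{m-3}\to\cC^0_{m-1}$ is $\nabla^*\nabla$ composed with a bundle automorphism, plus a compact operator. So it is Fredholm of index zero.

\begin{lemma}\label{le:crit}
Every sufficiently small zero $h$ of $\mathcal F_a$ defines a $\Gamma$-invariant vacuum black hole. The required smallness is locally uniform in $a$.
\end{lemma}

\begin{proof}
The equation is quasilinear elliptic up to smoothing terms, so $h$ is smooth. Near infinity it says that the Euclidean Laplacian of $h$ is $O(r^{4-2m})$. Since $2m-4>m$, we get $h=O(r^{2-m})$, and Schauder estimates give the decay of the derivatives.

Let $g=A^*(\hg_a+h)$. By the Bianchi identity, $(\mathcal G_a(h),\Lie_Xg)=0$ for compactly supported $X$. Hence $(B'_ah,B'_a\Lie_Xg)=0$ for all $X\in\cX$. The map $X\mapsto B'_a\Lie_Xg$ from $\cX$ to $L^2$ is close to $B'_a\cD_a$, so it is onto. Thus $B'_ah=0$, and then $\mathcal G_a(h)=0$. Now apply Lemma \ref{le:lor}.
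\end{proof}

\subsection{Bifurcations}
By Propositions \ref{pr:discrete} and \ref{pr:index}, there are infinitely many singular values $a_0\in(0,a_*)$, accumulating at $a_*$, such that $I$ takes different values on the two sides of $a_0$.

We use the following standard consequence of the continuation property of the Conley index, or of critical groups (\cite{SW}, \cite[Chapter 8]{MW}). Let $f_a$ be a smooth family of functions near $0\in\R^k$, each with a critical point at $0$. Suppose that this point is nondegenerate for $a\neq a_0$, and that its Morse index differs on the two sides of $a_0$. Then $f_{a_j}$ has a critical point $y_j\neq0$ for some sequence $(a_j,y_j)\to(a_0,0)$.

\begin{proposition}\label{pr:bif}
For each $a_0$ as above there are $\Gamma$-invariant vacuum black holes $g_j\to g_{a_0}$, and a proper $\Gamma$-invariant subalgebra $\mathfrak s\subsetneq\mathfrak{su}(n)$, such that the Killing algebra of $g_j$ has dimension at most $2+\dim\mathfrak s$.
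\end{proposition}

\begin{proof}
Let $\mathcal K=\ker Q'_{a_0}$. Choose smooth, compactly supported tensors $\eta_i$ dual to a basis of $\mathcal K$, and let $\mathcal W\subset H$ be their annihilator. The $\eta_i$ span a complement of the range of $d\mathcal F_{a_0}(0)$. By the implicit function theorem, for $(a,y)\in\R\times\mathcal K$ near $(a_0,0)$ there is a unique small $w(a,y)\in\mathcal W\cap\cC^2_{m-3}$ such that $\mathcal F_a(y+w)$ lies in the span of the $\eta_i$. Moreover $w=o(|y|)$. The critical points of $f_a(y)=\mathcal J_a(y+w(a,y))$ give zeros of $\mathcal F_a$. The Hessian of $f_a$ at $0$ is the Schur complement of $Q'_a$ with respect to $\mathcal W$.

We compare its Morse index with $I(a)$. Fix a small $\eps>0$, and let $a$ be close to $a_0$. For $0\leq s\leq\eps$, the Schur complement of $Q'_a+s\|\nabla\cdot\|^2$ is strictly increasing in $s$, and it is positive definite at $s=\eps$. Its nullity is the multiplicity of $-s$ as an eigenvalue of $L_a$. Hence the Morse index of $f_a$ is the number of eigenvalues of $L_a$ in $(-\eps,0)$. The spectral projection for $(-\infty,-\eps)$ is continuous in $a$, so this number differs from $I(a)$ by a constant.

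The Morse index therefore jumps at $a_0$, and we obtain critical points $y_j\neq0$. By Lemma \ref{le:crit} they give vacuum black holes. After passing to a subsequence,
\[
g_j=g_{a_j}+\eps_j\psi_j,\qquad \eps_j\to0,\qquad \psi_j\to\psi\in\mathcal K\setminus\{0\},
\]
with smooth convergence on compact sets.

Let $\mathcal T$ be the space of all Lie derivatives of $g_{a_0}$ on the exterior region. We need the following observation: if $\Lie_{X_j}g_{a_j}$ converges smoothly on compact sets, then its limit lies in $\mathcal T$. Indeed, all the $g_{a_j}$ have the same Killing algebra. So we may assume that the $1$-jet of $X_j$ at a fixed point is orthogonal to the jets of the Killing fields. These jets are bounded, since otherwise rescaling and (\ref{eq:transport}) would produce a further Killing field of $g_{a_0}$. By (\ref{eq:transport}) again, a subsequence of the $X_j$ converges. The same argument shows that $\mathcal T$ is closed.

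Define
\[
\mathfrak s=\{X\in\mathfrak{su}(n):\Lie_X\psi\in\mathcal T\}.
\]
This is a $\Gamma$-invariant subalgebra. Suppose that $\mathfrak s=\mathfrak{su}(n)$, and let $\bar\psi$ be the average of $\psi$. Since $\mathcal T$ is closed and $U(n)$-invariant, $\psi-\bar\psi=\Lie_Xg_{a_0}$ for some $X$. We may take $X$ to be $\Gamma$-invariant with zero average. Then $[\del_t,X]$ is a $\Gamma$-invariant Killing field with zero average, so it vanishes. By Lemma \ref{le:pure}, $\psi-\bar\psi\in\cD_{a_0}\cX$, and by Proposition \ref{pr:birk}, $\bar\psi\in\cD_{a_0}\cX$. Since $B'_{a_0}\psi=0$, this forces $\psi=0$, a contradiction. Thus $\mathfrak s$ is proper.

Finally, pass to a subsequence along which the Killing algebras of the $g_j$ have constant dimension. By (\ref{eq:transport}), after passing to a further subsequence, they converge to a subspace $\mathfrak k$ of $\R\del_t\oplus\mathfrak u(n)$ of the same dimension. If $X\in\mathfrak k\cap\mathfrak{su}(n)$ is the limit of Killing fields $X_j$ of $g_j$, then
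\[
\Lie_{X_j/\eps_j}g_{a_j}=-\Lie_{X_j}\psi_j\to-\Lie_X\psi .
\]
By the observation above, $X\in\mathfrak s$. Hence $\dim\mathfrak k\leq2+\dim\mathfrak s$.
\end{proof}

It remains to choose $\Gamma$.

\begin{proof}[Proof of Theorem \ref{th:1}]
Let $n$ be an odd prime. For $v\in\mathbb F_n^2$ let $W_v\in U(n)$ be the Weyl operators, that is, the products of powers of the cyclic shift and of $\mathrm{diag}(e^{2\pi ik/n})$. They form a basis of $\mathrm{End}(\C^n)$, and they are traceless for $v\neq0$. The product $W_vW_w$ is a multiple of $W_{v+w}$, and
\[
W_vW_w=e^{2\pi i\det(v,w)/n}W_wW_v .
\]
Choose $s\in SL_2(\mathbb F_n)$ of order $n+1$. It has no eigenline, and $-1$ is one of its powers. By the finite Stone--von Neumann theorem there is a unitary $U_s$ which conjugates each $W_v$ to a multiple of $W_{sv}$. Let $\Gamma$ be generated by the scalars, the $W_v$ and $U_s$. Then ($\Gamma1$) holds.

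Let $O$ be an $s$-orbit of nonzero vectors. The polynomial $\sum_{v\in O}|\langle W_vz,z\rangle|^2$ is $\Gamma$-invariant, and its mean on $S$ is $|O|/(n+1)\leq1$. At a unit eigenvector of $W_v$, $v\in O$, it is at least $2$, because $-v\in O$. So ($\Gamma2$) holds.

Let $\mathfrak s\neq0$ be a $\Gamma$-invariant subalgebra of $\mathfrak{su}(n)$. Conjugation by the Weyl operators acts on the lines $\C W_v$ by distinct characters. So $\mathfrak s\otimes\C$ is spanned by the $W_v$ with $v$ in some $s$-invariant set $\mathcal V$. By the commutation relation, $\mathcal V$ contains the sum of any two linearly independent elements of $\mathcal V$. If $v\in\mathcal V$, then $v$ and $sv$ are independent, so $\mathcal V$ contains $v+k\,sv$ for all $k$. Adding $v$ repeatedly, we see that it contains every vector outside the line $\mathbb F_nv$. By $s$-invariance it contains every nonzero vector, and so $\mathfrak s=\mathfrak{su}(n)$.

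Hence the subalgebra in Proposition \ref{pr:bif} is zero, and the Killing algebra of $g_j$ is spanned by $\del_t$ and $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $\Gamma$ be the group of unitary monomial matrices. Then ($\Gamma1$) holds, and the polynomial $\sum|z_k|^4$ gives ($\Gamma2$). The only nonzero proper $\Gamma$-invariant subalgebra of $\mathfrak{su}(n)$ is the diagonal one. By Proposition \ref{pr:bif}, the Killing algebra of $g_j$ is spanned by $\del_t$ and the $n$ coordinate rotations.

Up to sign, these rotations are the only $2\pi$-periodic Killing fields which vanish on a submanifold of codimension two. They are permuted by $\Gamma$, so their Komar angular momenta are equal. In a Myers--Perry metric these momenta are proportional to the rotation parameters \cite{MyP}. If $g_j$ were such a metric, its rotation parameters would be equal up to sign, and its Killing algebra would contain $\mathfrak u(n)$. This is a contradiction.
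\end{proof}

Several questions remain. Proposition \ref{pr:bif} yields sequences of solutions. To show that they lie on smooth branches one would need to know the kernel at the crossing, and that the crossing is transversal. Theorem \ref{th:1} holds for any $n\geq3$ which admits a group $\Gamma$ satisfying ($\Gamma1$) and ($\Gamma2$) and normalizing no nonzero proper subalgebra of $\mathfrak{su}(n)$. In the remaining odd dimensions, secondary bifurcations are a natural source of examples. We have not treated even dimensions, where the rotations have axes. The most interesting case left open is $D=5$. There (\ref{eq:BF}) has no solution, and a different family would have to be used.

\end{document}
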